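# A Simulation Theorem for Multi-Pass Streaming on Bounded-Degree Graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

Consider an algorithm that makes $p$ passes over the edges of an $n$-vertex graph of bounded degree and keeps $S$ bits of memory. One thing it can do is *explore*: sample some vertices, fetch their neighbors in the next pass, and repeat. Lower bounds for gap cycle counting, MAX-CUT and constraint satisfaction have shown, one problem at a time, that it can do little else.

We prove this for all problems at once. Every such algorithm can be simulated with $\mathrm{poly}(pS\log n)$ adjacency-list queries, at the price of renaming the vertices and changing an arbitrarily small constant fraction of the graph. The simulation keeps both the number of vertices and the degree bound. It assumes nothing about what the algorithm computes.

As a corollary, multi-pass streaming and query complexity are polynomially equivalent on bounded-degree graphs, for every Lipschitz graph parameter and for estimating the distance to every graph property. Every polynomial query lower bound for such a problem therefore becomes a streaming lower bound against polynomially many passes.

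## 1 Introduction

Two models dominate the study of sublinear algorithms for sparse graphs. A *streaming* algorithm sees every edge, possibly several times, but remembers little. A *query* algorithm [GR02] sees only the adjacency lists it asks for. A pass can answer a query, so streaming is at least as strong. This paper is about the converse.

### 1.1 Background and Motivation

Verbin and Yu [VY11] proved single-pass lower bounds for distinguishing short cycles from longer ones. Assadi, Kol, Saxena and Yu [AKSY20] gave the first multi-pass lower bounds for this problem. They derived bounds for MAX-CUT, matching size, property testing and more. Assadi and N [AN21] obtained the asymptotically optimal tradeoff for a noisy variant. In these works the matching algorithms only sample and explore.

Fei, Minzer and Wang [FMW25a, FMW25b, FMW26] then treated all constraint satisfaction problems (CSPs). They showed that beating the basic linear program requires $pS=\Omega(\sqrt n)$. This is the same threshold that Yoshida [Yos11] had found for query algorithms. They describe their result as a query-to-communication lifting for CSPs, and ask whether the connection extends to other approximation problems [FMW25b, Section 1.2].

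General transfers are known in the easy direction, from queries to streams [MMPS17, SSSV25]. In the hard direction, each result above analyzes a distribution designed for its own problem. This leaves the following question.

> *On bounded-degree graphs, can multi-pass streaming solve any robust problem that exploration cannot?*

### 1.2 Our Contributions

Up to polynomial factors, the answer is no. Call $G'$ *$t$-close* to $G$ if it is isomorphic to a graph obtained from $G$ by at most $t$ edge insertions and deletions.

> **Result 1.** Fix $\Delta\ge2$ and $\eta\in(0,1)$. There is $c>0$ such that the following holds for large $n$. Let $\mathcal A$ be a randomized $p$-pass, $S$-space algorithm for $n$-vertex graphs of maximum degree $\Delta$, with $pS\le n^c$. Then there is an algorithm $\mathcal Q$ making $O((pS)^4\log^2n)$ queries with this property.
>
> For every such graph $G$, there is a distribution over streams of graphs that have maximum degree $\Delta$ and are $\eta n$-close to $G$. The output of $\mathcal Q$ on $G$ is within total variation distance $\eta$ of the output of $\mathcal A$ on a stream from this distribution.

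A graph parameter is *Lipschitz* if it is invariant under isomorphism and one edge changes it by at most $1$. Examples are MAX-CUT, matching size, minimum bisection, the number of components, and the edit distance to any graph property.

> **Result 2.** Let $f$ be a Lipschitz parameter of graphs of maximum degree $\Delta$. Let $Q_\varepsilon(n)$ be the number of queries needed to estimate $f$ within $\varepsilon n$. Let $P_\varepsilon(n)$ be the least value of $pS$ for a streaming algorithm that does so. For every fixed $\eta>0$,
> $$Q_{\varepsilon+\eta}(n)\le\big(P_\varepsilon(n)\log n\big)^{O(1)}\qquad\text{and}\qquad P_\varepsilon(n)=O\big(Q_\varepsilon(n)^2\log n\big).$$

So polylogarithmic space and passes suffice for every $\varepsilon$ exactly when polylogarithmically many queries do.

**Example: minimum bisection.** Goldreich and Ron [GR02] showed that $\Omega(\sqrt n)$ queries are needed to tell a random cubic expander from two disjoint ones of half the size. The first has bisection width $\Omega(n)$ and the second has width $0$. By Result 1, every constant-factor streaming approximation of minimum bisection has $pS=n^{\Omega(1)}$. No communication problem has to be designed.

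**What we do not prove.** The exponent $c$ is small and depends on $\Delta$ and $\eta$. For cycle counting and CSPs, the specialized bounds above are therefore quantitatively stronger. We also do not relate the number of passes to the number of rounds of queries. Tolerance and the degree bound are both necessary (Remark 6.2).

### 1.3 Our Techniques

We turn the algorithm into a protocol for a constant number of players, each holding a matching. Our main tool is a *mixing lemma* valid for every underlying graph. It says that pseudorandom sets of inputs of the different players are almost independent, although the inputs themselves may determine one another. A second lemma shows that pseudorandomness can be maintained by revealing few edges.

Several ingredients are borrowed.

- We use the density-restoring partition of Göös, Pitassi and Watson [GPW17], with a threshold close to $1$ as in presampling [Unr07, CDGS18].
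- Fei, Minzer and Wang brought such partitions to matchings in streams, together with global hypercontractivity [KLLM24, FKLM24]. Our Lemma 3.2(d) is an inequality of that family. We prove the form we need.

The mixing lemma, its treatment of short cycles, and the simulation are new.

## 2 Technical Overview

This section is informal. Color the vertices at random, and give each pair of colors to one player. After a few deletions, every player holds a matching. Now rename the vertices at random. Each input alone is a uniformly random matching, and the graph is visible only in the correlations between inputs.

After each bit of communication, the speaker reveals some edges so that its remaining edges look random. The simulator places the revealed edges in the real graph by making queries. We would like the unrevealed parts to be independent. There are three obstacles.

**Global invariants.** A player can announce the parity of its permutation, an obstruction noted in the erratum of [AKSY20]. We therefore rematch a small fraction of each player's edges. This noise preserves all degrees and leaves only low-degree polynomials in the edges.

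**Degrees.** The players' vertex sets are correlated, and sketches can detect this [AMS99]. The effect on the probability of a transcript can be exponential, so it cannot be treated as an error. The simulator instead samples all these vertex sets at the start.

Given the vertex sets, we expand the probability of a transcript over subgraphs. A connected subgraph has up to $n$ copies, so each copy must contribute less than $1/n$. Hölder's inequality achieves this except for stars. Stars gain at their leaves, because a player does not know which of its vertices the other players use.

**Short cycles.** Two revealed vertices may be adjacent, or may have a common unrevealed neighbor. Players can detect either by hashing. Revealing all such configurations could cascade through the whole graph. We reveal only those to which the players are sensitive. To count them, we use the fact that the players sharing one color have *exactly* independent inputs. Each such configuration then has polynomially small probability, and $C$ bits of communication can force at most $C$ of them.

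## 3 Preliminaries and Problem Definition

### 3.1 Notation

Graphs are simple and have maximum degree at most $\Delta$. A query returns the neighbors of a vertex. Both kinds of algorithms may be non-uniform and have free random bits. We extend a streaming algorithm arbitrarily to streams that violate the degree bound. Logarithms are binary, and $(N)_d=N(N-1)\cdots(N-d+1)$.

We use two standard inequalities.

- **Bonami** [Bon70]. A polynomial $g$ of degree $d$ in uniform signs satisfies $\|g\|_q\le q^{d/2}\|g\|_2$ for $q\ge2$.
- **Finner** [Fin92]. Suppose nonnegative functions $f_i$ depend on independent variables, and each variable is read by at most $q$ of them. Then $\mathbb E\prod_if_i\le\prod_i\|f_i\|_q$.

### 3.2 Typed Graphs and the Communication Problem

Fix $L\ge\Delta+2$. A *typed graph* has a proper vertex coloring with $L$ colors in which the neighbors of each vertex have distinct colors. The *class* of a vertex is its color together with the set of its neighbors' colors. Two classes are *compatible* if the color of each lies in the set of the other.

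The *profile* lists the number $n_\kappa$ of vertices in each class, and the number $n_{\kappa\kappa'}$ of edges between each compatible pair. The graph is *$\beta$-rich* if all these numbers are at least $\beta n$. A *typed query* returns the class of a vertex, its neighbors, and their classes.

There is one player for each pair of colors, so there are $T=\binom L2$ players. The edges $G_i$ between the two colors of player $i$ form a matching. Their endpoints are the player's *left* and *right ports*, according to color.

**Noise.** Let $\theta=\Lambda n$ for a constant $\Lambda\ge1$. For perfect matchings $X,Y$ between the same two $N$-element sets, let $\mathrm{cyc}(X,Y)$ be the number of cycles of the permutation $Y^{-1}X$. A *noisy copy* of $Y$ is a matching $X$ drawn with probability proportional to $\theta^{\mathrm{cyc}(X,Y)}$. This is the Ewens distribution.

The *contraction* $Y/uv$ is obtained by deleting $u$ and $v$ and, if $uv\notin Y$, matching their former partners to each other. If $uv\in X$, then
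$$\mathrm{cyc}(X,Y)=\mathrm{cyc}(X\setminus uv,\;Y/uv)+\mathbf 1[uv\in Y].\tag{1}$$
This identity gives the following fact.

**Fact 3.1.** A noisy copy $X$ of $Y$ contains a given edge $uv$ with probability $\theta^{\mathbf 1[uv\in Y]}/(\theta+N-1)$. Given that it does, $X\setminus uv$ is a noisy copy of $Y/uv$.

**The problem.** Let $G$ be a $\beta$-rich typed graph. Replace each $G_i$ by an independent noisy copy $\tilde G_i$. The result $\tilde G$ is a typed graph with the same degrees. Choose a uniformly random bijection $x$ from the vertices to the *labels* $[n]$.

Player $i$ receives $X_i=x(\tilde G_i)$. The label sets of its left and right ports are its *sides*. The players run a deterministic blackboard protocol with $C\ge1$ bits and a fixed speaking order. The task is to sample its transcript.

**Parameters.** Given $\eta\in(0,1/10)$ and a large constant $A$, put
$$\delta=\frac\eta C,\qquad B=AC\log n,\qquad M=2\Big\lceil\frac{TB}\delta\Big\rceil+2C,\qquad\gamma=\frac1{8L}.$$
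Let $D_0=M$, $D_i=\lceil\log n\rceil^2D_{i-1}$, and $D=D_T$. Let $\zeta>0$ be sufficiently small in terms of $L$. We assume that $n$ is large and that $C\le n^c$, where $c$ is small enough that $D^{50}\le n^\zeta$. Constants hidden in $O(\zeta)$ depend only on $L$.

**Coefficients.** Let $h$ be a function on perfect matchings between two $N$-element sets. For tuples $a,b$ of $d$ distinct left and right labels, put
$$r(a,b)=\mathbb E[h(X)\mid X(a_t)=b_t\text{ for all }t].$$
Take further tuples $a',b'$ of distinct labels, disjoint from $a,b$. Define
$$\partial(a,a',b,b')=\sum_{I,I'\subseteq[d]}(-1)^{|I|+|I'|}\,r(a^I,b^{I'}),$$
where $a^I$ uses $a'_t$ in place of $a_t$ for $t\in I$. For the edge set $S=\{a_tb_t\}$, let $\hat h(S)$ be the average of $\partial$ over $a',b'$. Put $\hat h=0$ on tuples of edges that are not disjoint.

Let $\mathcal Nh(Y)$ be the mean of $h$ on a noisy copy of $Y$. Let $h^{\le k}$ be the projection of $h$ onto the span of the indicators $\mathbf 1[S\subseteq X]$ with $|S|\le k$. Call $h$ *regular* if $0\le h\le2^B$ and $\mathbb E[h\mid X\supseteq S]\le2^{|S|+1}$ for all $S$.

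**Lemma 3.2.** Let $\beta n/2\le N\le n$ and $k\le D$.

(a) The sum of $\hat h$ over all values of any one endpoint is zero.

(b) We have
$$\mathcal Nh^{\le k}(Y)=\sum_{S\subseteq Y,\ |S|\le k}\ \sum_{\sigma\in\mathrm{Sym}(S)}z_{|S|}(\sigma)\,\hat h(S^\sigma).$$
Here $S^\sigma$ permutes the right endpoints of $S$, and $z_0=1$. Moreover $|z_d(\sigma)|\le16(8D^2/N)^{|\sigma|}$, where $|\sigma|$ is the least number of transpositions with product $\sigma$.

(c) $\|\mathcal N(h-h^{\le k})\|_2\le2^{-\Omega(k)}\|h\|_2$ and $\|\mathcal Nh^{\le k}\|_\infty\le n^{k+1}\|h\|_2$.

(d) If $h$ is regular and $1\le d\le D$, then for every edge set $S_0$,
$$\sum_{S\supseteq S_0,\ |S|=d}\hat h(S)^2\le n^{d-|S_0|+\zeta d}.$$

The proof is in Appendix A.

### 3.3 The Revealing Process

We define a process that runs the protocol and reveals extra information. It is a deterministic function of $(x,\tilde G)$. It first reveals the partition $\tau=(W_\kappa)_\kappa$, where $W_\kappa$ is the set of labels of class $\kappa$. Its *state* consists of its history and the following data.

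- For each player, a set $F_i\subseteq\tilde G_i$ of *exposed* edges.
- The labels of the endpoints of exposed edges. These vertices are *roots*, and all others are *free*.
- For each player, a family $A_i\ni X_i$ of matchings between its sides, all containing $x(F_i)$. Initially it contains every matching.

Let $Y_i$ be $G_i$ contracted by $F_i$. We identify roots with their labels, and view $A_i$ as a family of matchings of the unexposed labels. Let $u_i$ be its density. Let $u_i(S)$ be its density among matchings that contain the edge set $S$.

A player has three operations.

- **Speak.** Send the next bit, and restrict $A_i$ accordingly.
- **Inspect** a set $U$ of ports on one side. Expose the edges of $X_i$ at $U$, and restrict $A_i$ accordingly.
- **Restore.** Start with $A'=A_i$. Choose an inclusion-maximal $S$ such that the density of $A'$ among matchings containing $S$ is at least $(1+\delta)^{|S|}$ times its overall density. The empty set always qualifies. Remove the *piece* $\{X\in A':X\supseteq S\}$ from $A'$, and repeat until $A'$ is empty. Replace $A_i$ by the piece containing $X_i$, and expose its set $S$.

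The choices in Restore depend only on $A_i$ and $x(F_i)$. A *checkpoint* of player $i$ is the start of the process or the end of one of its Restore operations. By maximality, at a checkpoint
$$u_i(S)\le(1+\delta)^{|S|}u_i\quad\text{for all }S.\tag{2}$$
Let $\bar u_i$ be the value of $u_i$ at the last checkpoint, and define
$$h_i=\mathbf 1_{A_i}/\bar u_i,\qquad\Phi_i=\log(1/\bar u_i)+\delta\cdot\#\{\text{edges exposed by Restore operations of }i\}.$$

The process *fails*, and stops, once more than $C$ ports have been inspected in total or some $\Phi_i$ exceeds $B$. Until then there are at most $M$ roots. Also, if player $i$ has only inspected since its last checkpoint, then $h_i$ is regular by (2), because $(1+\delta)^C\le2$.

**Heavy sets.** For regular $h_i$ and $1\le|S|\le D$, put
$$w_i(S)=\hat h_i(S)^2\,n^{-(1+2\zeta)|S|}.$$
By Lemma 3.2(d), these weights sum to at most $1$. For a set $U$ of ports on one side, let $w_i[U]$ be the total weight of the sets $S$ that cover $U$. For an edge set $S_0$, let $w_i[S_0]$ be the total weight of its supersets.

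A nonempty $U$ is *heavy* if $w_i[U]\ge n^{-\gamma|U|}$. A nonempty $S_0$ is *heavy* if $w_i[S_0]\ge n^{-(1+\gamma)|S_0|}$. Summing $w_i[\cdot]$ over all port sets of size $k$ on one side, or over all edge sets of size $k$, gives at most $D^k$. So there are at most
$$n^{(\gamma+\zeta)k}\text{ heavy port sets per side, and }\ n^{(1+\gamma+\zeta)k}\text{ heavy edge sets, of size }k.\tag{3}$$

A *chord* of player $i$ is an edge of $Y_i$ between two roots. A *wedge* of players $i\ne j$ is a free vertex whose neighbors in $Y_i$ and in $Y_j$ are both roots. A set of wedges of $i,j$ is *heavy* if its $Y_i$-neighbors are heavy for $i$ and its $Y_j$-neighbors are heavy for $j$.

A **turn** of player $i$ has three steps. Ties are broken by a fixed rule on labels.

1. *Clear chords:* while $i$ has a heavy set of chords, inspect their left ports.
2. Speak, unless the turn is silent.
3. Restore and then clear chords. Repeat until a clearing inspects nothing.

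The process takes one turn for each bit of the protocol. It then repeats the following for as long as possible.

- If some player has a heavy set of chords, that player takes a silent turn.
- Otherwise, if players $i,j$ have a heavy set of wedges, both inspect the corresponding root ports. Then each takes a silent turn.

Before failure there are at most $2C$ turns and $3C$ Restore operations.

### 3.4 Main Result

**Theorem 1.** For every protocol as above, there is an algorithm that, given the profile of $G$, makes $O(C^2\log n)$ typed queries in expectation. Its output is within total variation distance $2\eta$ of the transcript.

For a state $s$, let $\mathbb E_s$ denote expectation over $(x,\tilde G)$ conditioned on $\tau$, the labels of the roots, and $F_i\subseteq\tilde G_i$ for all $i$. It is *not* conditioned on the events $X_i\in A_i$. Under this distribution, the free labels are uniform within their classes. The unexposed parts of the $\tilde G_i$ are independent noisy copies of the $Y_i$.

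The theorem rests on two lemmas.

**Lemma 3.3 (Mixing).** With probability $1-o(1)$ over $\tau$, the following holds for every non-failed state $s$ and every set $I$ of players. Suppose that $h_i$ is regular for each $i\in I$, that no player in $I$ has a heavy set of chords, and that no two have a heavy set of wedges. Then
$$\Big|\,\mathbb E_s\prod_{i\in I}h_i(X_i)-\prod_{i\in I}\frac{u_i}{\bar u_i}\,\Big|\le n^{-\zeta}.$$

**Lemma 3.4 (Termination).** The process fails with probability $o(1)$.

*Proof of Theorem 1, assuming Lemmas 3.3 and 3.4.* The simulator samples $\tau$ from the profile and follows the process, with two rules.

- For inspections in step 1, and for wedge inspections, it draws the outcome from the distribution $\mathbb E_s$, ignoring $A_i$.
- It performs steps 2 and 3 of a turn together, on a sample from $\mathbb E_s$ conditioned on $X_i\in A_i$. It keeps only the resulting state.

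It aborts if the process fails or if the conditioning event is empty.

*Correctness.* Fix $\tau$ as in Lemma 3.3. Let $\pi(s)$ be the probability, given $\tau$, of the exposed edges and root labels of $s$. Let $\mu_i(s)=\mathbb E_s\mathbf 1_{A_i}(X_i)$.

The real process reaches $s$ exactly when these edges and labels occur and $X_i\in A_i$ for all $i$. At a final non-failed state, Lemma 3.3 applies to all players, and $u_i=\bar u_i$. Hence
$$\Pr[\text{real process reaches }s]\le(1+n^{-\zeta})\,\pi(s)\prod_iu_i(s).\tag{4}$$

Now follow the simulator along the same history. An inspection under the first rule, leading from $s'$ to $s''$, has probability $\pi(s'')/\pi(s')$. Steps 2 and 3 of a turn of player $i$, leading from $s'$ to $s''$, have probability
$$\frac{\pi(s'')}{\pi(s')}\cdot\frac{\mu_i(s'')}{\mu_i(s')}.$$
Player $i$ has no heavy set of chords at $s'$ or at $s''$. Suppose it has inspected $k$ ports between its last checkpoint and $s'$. Lemma 3.3 with $I=\{i\}$, together with (2), gives
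$$\mu_i(s')\le\big((1+\delta)^k+n^{-\zeta}\big)\,\bar u_i(s'),\qquad\mu_i(s'')\ge(1-n^{-\zeta})\,\bar u_i(s'').$$
The factors $\pi$ and $\bar u_i$ telescope, and the numbers $k$ sum to at most $C$. So the simulator reaches $s$ with probability at least $(1-o(1))e^{-\eta}\pi(s)\prod_iu_i(s)$. By (4) and Lemma 3.4, the total variation distance is at most $\eta+o(1)$.

*Queries.* The simulator queries every root. This determines all chords and wedges. It also determines all of $Y_i$, except for the edges of $G_i$ between two free vertices. The profile tells it how many of these remain for each pair of classes.

Each random experiment involves the ports of a single player. The simulator runs it on an imaginary matching with the same known edges and the same counts. It then maps each imaginary edge containing a new root to a uniformly random unused edge of $G_i$ with the same classes.

This gives the correct distribution, since the experiment is invariant under permuting unknown edges with the same classes. By richness, sampling random vertices finds such an edge in $O(1)$ expected queries. The total is $O(M)=O(C^2\log n)$. ∎

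### 3.5 The Proof of Result 1

Choose $\eta_0$ sufficiently small in terms of $\eta$ and $\Delta$. Take $L,\Lambda\ge2\Delta/\eta_0$. We convert $G$ into a rich typed graph whose exact profile is known.

**Coloring.** Give each vertex a random color, and put it in a set $V_0$ with probability $\eta_0$. Delete an edge $uv$ if any of the following holds:

- it meets $V_0$;
- its endpoints have the same color;
- one endpoint has another $G$-neighbor with the color of the other endpoint.

Each edge is deleted with probability $O(\eta_0)$. What remains on $V\setminus V_0$ is a typed graph $G^\circ$. A typed query to it costs $O(1)$ queries to $G$, with the coins sampled lazily.

**Padding.** A nonnegative integer vector is a profile exactly when
$$\sum_{\kappa'\text{ of color }\alpha}n_{\kappa\kappa'}=n_\kappa$$
for every class $\kappa$ and every color $\alpha$ in its set. Indeed, the ports can then be paired arbitrarily. By symmetry among the colors, there is a solution with all $n_{\kappa\kappa'}=1$ and all $n_\kappa$ equal. Let $H$ be a typed graph with this profile.

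Let $Q=O(C^2\log n)$ be a cap on the number of queries in Theorem 1, exceeded with probability at most $\eta_0$. Let $\rho=\eta_1/Q$ for a small constant $\eta_1$. With $O(\rho^{-2})$ samples, estimate the profile of $G^\circ$ within $\rho n$ in every entry, with probability $1-\eta_0$.

Choose any typed graph whose profile is within $\rho n$ of the estimate. Add $\lceil2\beta n\rceil$ copies of $H$, and then isolated vertices until there are $n$ vertices. There is room if $\beta$ is a small enough constant, since $|V_0|\ge\eta_0n/2$ with probability $1-o(1)$. Call the resulting profile $z$.

The difference between $z$ and the profile of $G^\circ$ is itself a profile. It has $|V_0|$ vertices, and all its entries are at least $\beta n$. Put a uniformly random typed graph with this profile on $V_0$. Together with $G^\circ$, it forms a $\beta$-rich graph $G^+$ with the known profile $z$.

We know the profile of the padding only within $2\rho n$. We answer queries to it lazily. A sampled vertex gets a class, and an unexplored port gets a new neighbor and its class, according to the estimated frequencies. Each answer is within $O(\rho+Q/n)$ in total variation of its true conditional distribution. So the total error is at most $\eta_0$ for small $\eta_1$.

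**Simulation.** Let the stream list $X_1,\dots,X_T$ for the graph $G^+$, each in lexicographic order. Fix the random bits of $\mathcal A$. The players run it by writing its memory on the blackboard, so $C=pTS$, and the transcript determines the output. Apply Theorem 1 with accuracy $\eta_0$. The total number of queries is $O(Q^2)=O((pS)^4\log^2n)$.

By Fact 3.1, noise moves each edge with probability at most $1/\Lambda$. So deletions, padding and noise change $O(\Delta\eta_0n)$ edges in expectation. By Markov's inequality, the streamed graph is $\eta n$-close to $G$ except with probability $O(\Delta\eta_0/\eta)$. In that case, or if the construction fails, we define the stream to list $G$ itself. All errors sum to less than $\eta$. ∎

## 4 The Mixing Lemma (Lemma 3.3)

### 4.1 Typical Partitions

We first record the two properties of $\tau$ that we need. Both hold because a player does not see the classes of its labels.

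**Claim 4.1.** With probability $1-o(1)$ over $\tau$, the following hold for every non-failed state $s$ and every player $i$.

(i) Take $d\le D$. Fix the labels of all but $\ell$ of the $2d$ endpoints of $\hat h_i$. Assign to each remaining endpoint a class that occurs on its side. Then
$$\Big|\sum_{\text{free labels in these classes}}\hat h_i\Big|\le n^{\zeta\ell}\Big(\sum_{\text{all labels}}\hat h_i^2\Big)^{1/2}.$$

(ii) $\mathbb E_s\big|\mathcal N(h_i-h_i^{\le D_i})(x(Y_i))\big|\le2^{-\Omega(D_i)}$.

*Proof.* Condition on the sides of player $i$. The function $h_i$ is determined by the transcript, the player's sequence of operations, and the label pairs it exposed. So there are $n^{O(M)}$ candidates, and this list does not depend on the rest of $\tau$. Fix a candidate and a set $R$ of at most $M$ root labels.

(i) The classes partition each side uniformly at random, with prescribed sizes. Equivalently, assign classes independently with the corresponding probabilities $p_\kappa$, and condition on an event of probability $n^{-O(1)}$. We work with independent classes.

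By Lemma 3.2(a), each indicator $\mathbf 1[a\in W_\kappa\setminus R]$ in the sum may be replaced by $\mathbf 1[a\in W_\kappa\setminus R]-p_\kappa$. Split the sum according to which endpoints lie in $R$, and their values. There are at most $(M+1)^\ell$ parts.

Each part is a multilinear form in bounded centered variables, which are independent for different labels. By symmetrization and Bonami's inequality, its $q$-norm is at most $(q\ell)^{\ell/2}(\sum\hat h_i^2)^{1/2}$. With $q=D^2$, Markov's inequality shows that (i) fails with probability at most $2^{-q}$. A union bound over the $n^{O(D)}$ choices finishes this part.

(ii) Let $f=|\mathcal N(h_i-h_i^{\le D_i})|$. By Lemma 3.2(c), its mean is at most $2^{B-\Omega(D_i)}$. For a matching $Z$ between the full sides, let $f^*(Z)$ be the sum of $f(Z'\setminus x(F_i))$ over all $Z'\supseteq x(F_i)$ that differ from $Z$ in at most $M$ edges. The mean of $f^*$ is at most $n^{2M}$ times that of $f$.

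Since $Y_i\cup F_i$ differs from $G_i$ in at most $M$ edges, we have $f(x(Y_i))\le f^*(x(G_i))$. Given the sides, $x(G_i)$ is uniform. So with probability $1-o(1)$, Markov's inequality and a union bound give
$$\mathbb E[f^*(x(G_i))\mid\tau]\le n^{O(M)}2^{B-\Omega(D_i)}$$
for every candidate. Conditioning on the root labels costs a further factor of at most $n^M$. Finally, $D_i\ge M\log^2n$. ∎

### 4.2 Expansion into Patterns

Fix such a $\tau$, and a state $s$ and set $I$ as in the lemma. Averaging over the noise gives
$$\mathbb E_s\prod_{i\in I}h_i(X_i)=\mathbb E_s\prod_{i\in I}\mathcal Nh_i(x(Y_i)).$$
Replace each $h_i$ by $h_i^{\le D_i}$, in increasing order of $i$. By Claim 4.1(ii) and Lemma 3.2(c), the replacement for player $i$ costs at most $2^{-\Omega(D_i)}\,2^{TB}\,n^{O(D_{i-1})}\le1/n$.

Now expand using Lemma 3.2(b). We get a sum over subgraphs $K\subseteq\bigcup_{i\in I}Y_i$ and tuples $\sigma=(\sigma_i)$ of permutations. The empty subgraph contributes $\prod_iu_i/\bar u_i$.

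Suppose $K$ has $m\ge1$ edges and $v$ free vertices. These vertices receive distinct labels. By inclusion–exclusion, a sum over distinct labels equals a sum over partitions $P$ of the free vertices, with labels constant on blocks. The coefficient of $P$ is $\prod_{b\in P}(-1)^{|b|-1}(|b|-1)!$. Each block lies within a class. A block in which one player has two edges contributes zero.

For a triple $(K,\sigma,P)$, apply $\sigma$ and merge the blocks to obtain a *pattern* $J$. The edges $J_i$ of each player form a matching. Since two colors determine a player, $J$ is simple and has maximum degree below $L$. Let
$$t(J)=\mathbb E\prod_{i\in I}\hat h_i(x(J_i)),$$
where now each free vertex of $J$ gets an *independent* uniform free label from its class.

The pattern arises from $K$ by $k=\sum_i|\sigma_i|+v-|P|$ *moves*. A move either switches the right endpoints of two edges of one player, or merges two free vertices. The triple contributes at most $n^{O(\zeta)m-k}|t(J)|$ in absolute value.

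A *component* is a maximal set of edges connected through free vertices. Let $\mathrm{un}(\cdot)$ count the components that contain no root. A component is *critical* if it is an edge between two roots, or one free vertex joined to at least two roots.

Undo the moves one at a time, starting from $J$. A critical component of $J$ is *touched* if some step splits its free vertex or switches one of its edges. Let $k_0$ be the number of touched critical components.

**Claim 4.2.** $\mathrm{un}(K)\le\mathrm{un}(J)+k-k_0/2$.

*Proof.* Identify all roots to one vertex $o$. Then $\mathrm{un}$ counts the connected components not containing $o$. A split or a switch increases this number by at most one.

Consider the first step that touches a given critical component. If it is a split, both parts remain adjacent to $o$. If it is a switch, the two endpoints of the critical edge remain connected: they are both $o$, or they are joined by an edge of another player. So all four endpoints are connected afterwards.

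In either case $\mathrm{un}$ does not increase. One step touches at most two components. ∎

The *shape* of a triple forgets the names of the free vertices but keeps their classes. There are $n^{O(\zeta)m}$ shapes with $m$ edges. A vertex has at most one neighbor of each color, so each shape occurs at most $n^{\mathrm{un}(K)}$ times. By Claim 4.2, the total contribution of a shape is at most
$$Z=n^{O(\zeta)m+\mathrm{un}(J)-k_0/2}\,|t(J)|.\tag{5}$$

### 4.3 Bounding a Pattern

Fix a shape that occurs. Write $m=m_1+m_2+m_3$, where:

- $m_2$ counts untouched edges between two roots;
- $m_3$ counts the edges of the other untouched critical components;
- $m_1$ counts the rest.

Untouched critical components are also components of $K$. So they are actual chords and wedges of the state.

**Claim 4.3.** $Z\le n^{O(\zeta)m-m_1/(2L^2)}$.

*Proof.* A *leaf* is a free vertex of degree one. Its label appears in only one factor of $t(J)$, so we average over the leaves first.

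Suppose player $i$ has $\ell$ leaves. By Claim 4.1(i), its averaged factor is at most $n^{O(\zeta)\ell-\ell/2}f_i$ in absolute value, where
$$f_i=\Big(n^{-\ell}\sum_{\text{leaf labels}}\hat h_i^2\Big)^{1/2}.$$

Call an edge *inner* if both endpoints are free. By Lemma 3.2(d), after dividing $f_i$ by $n^{O(\zeta)m}$, the following holds with $q=2$:

> $(*_q)$ For every set $E$ of inner edges of player $i$, and every fixing of the other labels, the mean of $f_i^q$ over the labels of $E$ is at most $n^{-|E|}$.

The case $E=\emptyset$ says $f_i\le1$. So $(*_q)$ implies $(*_{q'})$ for all $q'\ge q$.

For each component, let $q$ be the larger of $2$ and its maximum degree. Integrate out the components in increasing order of $q$. For one component, Finner's inequality bounds the mean of $\prod_if_i$ by the product of the $q$-norms over that component's labels.

If player $i$ has $e_i$ inner edges there, then $n^{e_i/q}\|f_i\|_q$ again satisfies $(*_q)$ as a function of the remaining labels. So we may continue. A component with $e$ inner edges and $\ell$ leaves thus contributes a factor $n^{-(e/q+\ell/2)}$.

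Let the component have $m'$ edges. We bound this exponent in each non-critical case.

- **No root, a star.** The exponent is at least $1+m'/2$. This includes a single edge.
- **No root, not a star.** Here $m'\ge q+1$, so the exponent is at least $m'/q\ge1+m'/L^2$.
- **With a root.** Either it is one edge to a leaf, with exponent $1/2$, or $e\ge1$ and $m'\le2eL$. In both cases the exponent is at least $m'/(2L^2)$.

In the first two cases, the term $1$ cancels the component's share of $\mathrm{un}(J)$ in (5). Finally, a touched critical component has at most $L$ edges and contributes $n^{-1/2}$ through $k_0$. ∎

**Claim 4.4.** We have both
$$Z\le n^{O(\zeta)m+2m_1-\gamma m_2/(2T)}\qquad\text{and}\qquad Z\le n^{O(\zeta)m+2m_1+m_2-\gamma m_3/(2LT^2)}.$$

*Proof.* Pick a player $i$ with $J_i\ne\emptyset$, and let $S_0$ be its edges in $J$ between two roots. Bound the other factors by their suprema using Lemma 3.2(d), and apply Cauchy–Schwarz. Each edge of $J_i\setminus S_0$ has at least one random label. Therefore
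$$t(J)^2\le n^{O(\zeta)m+|S_0|}\sum_Sw_i(S),\tag{6}$$
where $S$ ranges over sets that contain $S_0$ and cover the roots of $J_i$. Also $\mathrm{un}(J)\le m_1$. If $m_2=0$ or $m_3=0$, the corresponding bound follows from Claim 4.3.

For the first bound, choose a player with $k'\ge m_2/T$ untouched chords. They do not form a heavy set, so the sum in (6) is below $n^{-(1+\gamma)k'}$. Moreover $|S_0|\le k'+m_1$.

For the second, some pair of players shares $k'\ge m_3/(LT^2)$ untouched wedges. They do not form a heavy set. So for one of the two players, the sum in (6) is below $n^{-\gamma k'}$. Moreover $|S_0|\le m_1+m_2$. ∎

*Proof of Lemma 3.3.* Consider the three exponents in Claims 4.3 and 4.4, without the term $O(\zeta)m$. If all three exceed $-\gamma_1m$, then in turn $m_1$, $m_2$ and $m_3$ are all $O(\gamma_1m)$. This contradicts $m=m_1+m_2+m_3$ for a small enough $\gamma_1>0$ that depends only on $L$.

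So every shape contributes at most $n^{(O(\zeta)-\gamma_1)m}$. For small $\zeta$, summing over shapes and adding the truncation error gives
$$\sum_{m\ge1}n^{-\gamma_1m/2}+T/n\le n^{-\zeta}.\qquad∎$$

## 5 The Termination Lemma (Lemma 3.4)

We treat the two kinds of failure separately. In both, we guess how the process proceeds and take a union bound over the guesses.

### 5.1 The Potentials Stay Small

Fix a player $i$. Guess the transcript, the order of the player's operations, and the at most $C$ labels it inspects. There are $n^{O(C)}$ guesses. For a fixed guess, the player's part of the process depends only on $X_i$, which is uniform given its sides. We discard $X_i$ if it contradicts the guess.

Consider a checkpoint with density $u$. Given the history, $X_i$ is uniform in $A_i$. Before the next checkpoint the player inspects some ports, possibly speaks, and restores. Let $S$ be the inspected edges, and let $P_0(S)$ be their probability for a uniform matching.

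Measure densities among matchings containing $S$. Let $u'$ be the density of the remainder $A'$ just before the piece of $X_i$ is removed. By the choice of pieces, and since $\log(1+\delta)\ge\delta$, the potential $\Phi_i$ increases by at most $\log(u/u')$.

The sum over pieces of their density divided by $\sqrt{u'}$ is at most $\int_0^{u_i(S)}y^{-1/2}\,dy$. Hence
$$\mathbb E\sqrt{u/u'}\le\sum_SP_0(S)\cdot2\sqrt{u_i(S)/u}\le2,$$
by Jensen's inequality and $\sum_SP_0(S)u_i(S)=u$.

So $\mathbb E\,2^{\Phi_i/2}$ at most doubles at each of the at most $3C$ checkpoints. The probability that some potential exceeds $B$ is at most $n^{O(C)}2^{-B/2}$. This is $o(1)$ when $A$ is large.

### 5.2 Few Ports Are Inspected

A *request* is one inspection of a heavy set of chords, or one joint inspection for a heavy set of wedges. Its *size* is the number of ports inspected. We assign each request a color.

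- A wedge request gets the color shared by its two players.
- Consider a request for $k$ chords of player $i$, with right ports $U$. It gets the player's left color if $w_i[U]\ge n^{-k/2}$, and its right color otherwise.

Suppose the process fails when the total size reaches $t>C$. Then the requests of some color $\omega$ have total size at least $t/L$.

Guess $\omega$ and the *outline* of the process. The outline consists of the transcript and the sequence of operations, with their players, kinds, sizes and colors. There are $2^{O(t)}$ guesses.

**Independence.** Look only at the players that have $\omega$ as one of their colors, and call them the *star*. Condition on their sides. Their other colors are distinct, so the labels on their outer sides are permuted independently. Thus the pairs $(X_i,x(G_i))$ in the star are independent, each with law proportional to $\theta^{\mathrm{cyc}}$. Their operations also determine the labels of all roots of color $\omega$.

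For this analysis, let an inspection of $U$ also report the partners of $U$ in $x(Y_i)$. Given these partners and the exposed edges, contraction is a bijection onto the matchings of the remaining ports. By (1), the law is therefore preserved. Given the reported history, $X_i$ is uniform in $A_i$, and $x(Y_i)$ is a noisy copy of its unexposed part. The same holds after Speak and Restore.

Consequently, a run of inspections that starts at a checkpoint and exposes $S$ has probability $u_i(S)/u_i$ times its probability with no constraint $A_i$. By (2), this factor is at most $2^{|S|}$.

So at a total cost of $2^t$, we may compute as if inspections were unconstrained. The reported partners are then uniformly random. Any $k$ prescribed values occur with probability at most $n^{(\zeta-1)k}$.

**Counting executions.** Follow the outline on the star. At each request, branch over all label sets that satisfy the necessary conditions below. The real execution is one of the branches. We bound the expected number of surviving branches per request.

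1. *$k$ wedges, with one player in the star.* Its port set must be heavy. By (3), there are at most $n^{(\gamma+\zeta)k}$ branches.
2. *$k$ chords of a player in the star, with color other than $\omega$.* The set must be heavy and lie in $x(Y_i)$. By (3), the expected number is at most $n^{(\gamma+2\zeta)k}$.
3. *$k$ wedges of color $\omega$, so the size is $2k$.* Both port sets must be heavy, and their partner sets must agree. The expected number is at most $n^{(2\gamma-1+O(\zeta))k}$.
4. *$k$ chords, where $\omega$ is the left color.* The left ports are roots, which leaves $M^k$ choices. The right ports $U$ satisfy $w_i[U]\ge n^{-k/2}$, which leaves $D^kn^{k/2}$ choices. There are $k!$ pairings, and the set must lie in $x(Y_i)$. The expected number is at most $n^{(-1/2+O(\zeta))k}$.
5. *$k$ chords, where $\omega$ is the right color.* The right ports $U$ are roots, which leaves $M^k$ choices. The weights $w_i[S_0]$ of the edge sets with right ports $U$ sum to $w_i[U]<n^{-k/2}$. So at most $n^{(1/2+\gamma)k}$ of them are heavy. The expected number is at most $n^{(\gamma-1/2+O(\zeta))k}$.

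The outcomes of Speak and Restore have conditional probabilities summing to at most one. Thus each unit of size contributes at most $n^{\gamma+O(\zeta)}$, and each unit of color $\omega$ contributes a further $n^{-1/2}$.

Since $\gamma=1/(8L)$, the failure probability is at most
$$\sum_{t>C}2^{O(t)}\,n^{(\gamma+O(\zeta))t-t/(2L)}\le\sum_{t>C}2^{O(t)}n^{-t/(4L)}=o(1).\qquad∎$$

## 6 Graph Streaming Lower Bounds

*Proof of Result 2.* A query algorithm can be run with one pass per query, storing all answers in $O(Q\log n)$ bits. This gives the second inequality.

For the first, take a streaming algorithm with success probability $2/3$, and assume $\eta<1/10$. If $pS>n^c$, query the whole graph, using $n\le(pS)^{1/c}$ queries. Otherwise apply Result 1.

Every streamed graph has $f$-value within $\eta n$ of $f(G)$. So the simulator is within $(\varepsilon+\eta)n$ with probability at least $2/3-\eta>1/2$. Take the median of $O(1)$ runs. ∎

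**Corollary 6.1.** Let $\mathcal P$ be a property of graphs of maximum degree $\Delta$, and fix $\varepsilon>0$. Suppose that distinguishing graphs in $\mathcal P$ from graphs at edit distance at least $\varepsilon n$ requires $n^{\Omega(1)}$ queries. Then every streaming algorithm that estimates the distance to $\mathcal P$ within $\varepsilon n/3$ has $pS=n^{\Omega(1)}$.

*Proof.* The distance is Lipschitz. Result 2 with $\eta=\varepsilon/10$ gives a query algorithm with error below $\varepsilon n/2$, and hence a tester. ∎

For suitable $\Delta$ and $\varepsilon$, polynomial query lower bounds are known for bipartiteness and expansion [GR02], for $3$-colorability [BOT02], and for isomorphism to a suitable fixed graph [Gol19]. The corollary applies to all of them.

**Remark 6.2.** Neither hypothesis can be dropped.

- The parity of the number of edges takes one bit in a stream, but $\Omega(n)$ queries. So tolerance to edge changes is needed.
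- Without a degree bound, counting edges detects a clique on $\sqrt n$ vertices among isolated ones. Finding it takes $\Omega(\sqrt n)$ queries.

## Appendix A: Tools from Analysis on the Symmetric Group

We prove Lemma 3.2. Identify both sides with $[N]$.

### A.1 The Expansion: Parts (a) and (b)

Let $\mathcal U_d$ be the space of functions on $[N]^d$ that vanish on tuples with a repeated entry and sum to zero in each coordinate. The group $S_d$ acts on it by permuting coordinates. The *overlap* of two injective tuples $a,a'$ is the partial bijection $\{(s,t):a_s=a'_t\}$.

Suppose a kernel $k(a,a')$ on injective tuples depends only on the overlap. Then it acts on $\mathcal U_d$ as
$$\sum_{\sigma\in S_d}\Big(\sum_{\pi\subseteq\sigma}(-1)^{d-|\pi|}k(\pi)\Big)\sigma.\tag{7}$$
To see this, expand $k$ by Möbius inversion in the indicators "the overlap contains $\pi$". If $\pi$ is not total, some coordinate of $a'$ is summed freely and the term vanishes. For the same reason, the kernel annihilates $\mathcal U_d$ if $a$ is shorter than $a'$.

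For disjoint injective $a,a'$, let $e_{a,a'}=\bigotimes_t(\mathbf 1_{a_t}-\mathbf 1_{a'_t})$, which lies in $\mathcal U_d$. Define $(\nabla v)(a)=\mathbb E_{a'}\langle e_{a,a'},v\rangle$ for injective $a$, and zero otherwise. Swapping $a_t$ with $a'_t$ shows that
$$\nabla=2^{-d}(N)_d\,\mathbb E\big[e_{a,a'}e_{a,a'}^{\top}\big].$$
So $\nabla$ is symmetric, with range in $\mathcal U_d$. Since $\hat h=(\nabla\otimes\nabla)r$, part (a) follows.

The kernel of $\nabla$ is $(-1)^{d-|\pi|}/(N-d)_{d-|\pi|}$ if $\pi\subseteq\mathrm{id}$, and zero otherwise. By (7), it acts on $\mathcal U_d$ as the central element $\varphi$ with
$$\varphi(\sigma)=\sum_j\binom{\mathrm{fix}(\sigma)}j\frac1{(N-d)_{d-j}}.$$
The norm $\|y\|=\sum_\sigma|y(\sigma)|\,(N/8D^2)^{|\sigma|}$ on the group algebra is submultiplicative. At most $d^{2k}$ permutations have $|\sigma|=k$. We have $\varphi(\mathrm{id})=1+O(d/N)$, and $\varphi(\sigma)\le2(2/N)^{|\sigma|+1}$ for $\sigma\ne\mathrm{id}$. So $\|\varphi-1\|\le1/2$, and $\varphi$ is invertible with $\|\varphi^{-1}\|\le2$.

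Consider tensors $v\in\mathcal U_d\otimes\mathcal U_d$ that are invariant under permuting both tuples simultaneously. A central element acts on them in the same way from either side. Put $v[X]=\sum_av(a,X(a))$, and let $\mathcal V_d$ be the space of these functions.

For injective tuples, the probability that $X(a)=b$ and $X(a')=b'$ is $1/(N)_{2d-|\pi|}$ if the left and right overlaps both equal $\pi$. It is zero if they differ. Applying (7) on both sides gives
$$\mathbb E\,v[X]\,v'[X]=\frac{d!}{(N)_d}\langle\varphi v,v'\rangle.$$

The same computation with a shorter tuple shows that $\mathcal V_d$ is orthogonal to all functions of degree below $d$. On injective tuples, the orthogonal complement of $\mathcal U_d$ is spanned by functions that ignore a coordinate, and these yield functions of $X$ of lower degree. So $\mathcal V_0\oplus\dots\oplus\mathcal V_k$ is the whole space of degree at most $k$.

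We also have $\mathbb E\,h(X)v'[X]=\langle r,v'\rangle/(N)_d$. The projection of $r$ onto $\mathcal U_d\otimes\mathcal U_d$ is $\varphi^{-2}\hat h$. Hence the projection of $h$ onto $\mathcal V_d$ is $v[\cdot]$, with $v=\varphi^{-3}\hat h/d!$.

By Fact 3.1, a noisy copy of the identity maps $a$ to $a'$ with probability $\theta^{\mathrm{cyc}(\pi)}/\prod_{j=1}^d(\theta+N-j)$. Here $\mathrm{cyc}(\pi)$ counts the cycles of the overlap. The alternating sum in (7) factors over the cycles of $\sigma$. So $\mathcal N$ acts on $\mathcal V_d$ as the central element
$$\nu(\sigma)=\frac{(\theta-1)^{\mathrm{cyc}(\sigma)}}{\prod_{j=1}^d(\theta+N-j)}\le\theta^{-|\sigma|}.$$
Since $\theta\ge N$, we have $\|\nu\|\le2$. Part (b) holds with $z_d=\nu\varphi^{-3}$, whose norm is at most $16$.

### A.2 High Degrees: Part (c)

We use two known facts.

- Functions of degree at most $k$ are spanned by the matrix entries of the irreducible representations $\lambda\vdash N$ with $\lambda_1\ge N-k$ [EFP11].
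- The element $\sum_g\theta^{\mathrm{cyc}(g)}g$ acts on $\lambda$ as the scalar $\prod_{\square\in\lambda}(\theta+\mathrm{ct}(\square))$, where $\mathrm{ct}$ is column minus row [Juc74].

List the boxes of $\lambda$ row by row. The eigenvalue of $\mathcal N$ is $\prod_j(\theta+\mathrm{ct}_j)/(\theta+j-1)$, and every factor lies in $(0,1]$.

Suppose $\lambda_1<N-k$. If $\lambda_1\ge N/2$, every box outside the first row has $j-1-\mathrm{ct}_j\ge N/4$. Otherwise this holds for every $j>3N/4$. Either way, at least $k$ factors are at most $1-N/(4\theta+4N)$. This proves the first bound.

The space of degree at most $k$ is translation-invariant and has dimension at most $n^{2k+2}$. So its members satisfy $\|g\|_\infty\le n^{k+1}\|g\|_2$. This proves the second bound.

### A.3 The Level Inequality: Part (d)

Put $\Gamma=D^{10}$. We prove the following by induction on $d\le D$.

> Let $\beta n/4+d\le N\le n$ and $\lambda>0$. Suppose $0\le h\le\lambda2^B$ and $\mathbb E[h\mid X\supseteq S]\le\lambda2^{|S|}$ for all $S$. Then $W:=\mathbb E\,\partial^2\le\lambda^2(\Gamma/n)^d$.

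The case $d=0$ is immediate.

Let $d\ge1$, and fix all four labels in $j\ge1$ of the coordinates. Then $\partial$ is a signed sum of $4^j$ differences of order $d-j$. Each belongs to a restriction of $h$ to matchings containing $j$ given edges. Such a restriction satisfies the hypothesis with $\lambda2^j$.

Requiring the other labels to avoid $O(D^2)$ given labels increases a nonnegative mean by a factor of at most $2$. So by induction,
$$\mathbb E[\partial^2\mid j\text{ coordinates fixed}]\le2\cdot64^j\lambda^2(\Gamma/n)^{d-j}.\tag{8}$$

The function $\partial$ changes sign under each swap $a_t\leftrightarrow a'_t$ or $b_t\leftrightarrow b'_t$. Writing $\psi(a,b,b')=\mathbb E_{a'}\partial$, we get
$$W=4^d\,\mathbb E[r(a,b)\,\partial]=4^d\,\mathbb E[h(X)g(X)],\qquad g(X)=\mathbb E_{a,a''}\,\psi(a,X(a),X(a'')).$$
Here $a,a''$ are disjoint injective tuples. Let $q=2\lceil B\rceil\le D$. Hölder's inequality gives $W\le4^d\cdot2\lambda\|g\|_q$.

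To bound $\|g\|_q$, choose $m=\lfloor N/2\rfloor$ disjoint ordered pairs of left labels at random. For a set $I$ of $d$ of these pairs, let $\psi_I$ be the corresponding value of $\psi$. Then $g$ is the mean, over the choice of pairs, of $\binom md^{-1}\sum_I\psi_I$.

Condition on the unordered image of each pair under $X$. The orders of the images are independent signs, and $\psi_I$ is a multiple of the product of the signs in $I$. By Jensen's and Bonami's inequalities,
$$\|g\|_q^2\le q^d\binom md^{-2}\Big\|\sum_I\psi_I^2\Big\|_{q/2}.$$

Expand the $(q/2)$-th power as a sum over $I_1,\dots,I_{q/2}$, and take expectations one factor at a time. At most $(qd)^jm^{d-j}$ choices of $I_t$ share exactly $j$ pairs with the earlier sets. Given the labels and images of the earlier pairs, the mean of $\psi_{I_t}^2$ is at most $2W$ if $j=0$. It is at most twice the bound (8) if $j\ge1$. Hence
$$\Big\|\sum_I\psi_I^2\Big\|_{q/2}\le2n^dW+4\lambda^2\sum_{j\ge1}(64qd)^j\Gamma^{d-j}\le2n^dW+\lambda^2\Gamma^d.$$

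Using $\binom md\ge(m/d)^d$ and $m=\Omega(n)$, we obtain
$$W^2\le\lambda^2(D^4/n)^d\big(W+\lambda^2(\Gamma/n)^d\big).$$
If $W>\lambda^2(\Gamma/n)^d$, this gives $W\le2\lambda^2(D^4/n)^d$, a contradiction. The induction is complete.

Finally, let $h$ be regular, take $\lambda=2$, and put $j=|S_0|$. By Jensen's inequality and (8), or the bound on $W$ when $j=0$, the mean of $\hat h(S)^2$ over $S\supseteq S_0$ is at most $8\cdot64^j(\Gamma/n)^{d-j}$. There are at most $n^{2(d-j)}$ such sets. Since $D^{50}\le n^\zeta$, part (d) follows. ∎
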